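\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\dlp}{d_{\mathrm{LP}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\title{Strong functional approximations via Stein's method\\ of exchangeable pairs}
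\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
From an exchangeable pair with a linear regression property we construct a single Gaussian coupling and bound its error in every direction. The bound involves neither the dimension nor the conditioning of the covariance. For stochastic processes, this replaces the smooth test functions in Kasprzak's functional exchangeable-pair theorem by Wasserstein and L\'evy--Prokhorov distances for the supremum norm. We deduce the optimal rate in the functional combinatorial central limit theorem under a moment of any order $p>2$, for vector-valued arrays. We also couple the empirical process of an arbitrary distribution function on $\R^d$ with a Brownian bridge at the rate $n^{-1/2}(\log n)^{d+3/2}$.

\medskip\noindent
\textbf{R\'esum\'e:} \`A partir d'une paire \'echangeable, nous construisons un couplage gaussien dont l'erreur est contr\^ol\'ee dans chaque direction, ind\'ependamment de la dimension. Nous en d\'eduisons la vitesse optimale dans le principe d'invariance combinatoire, ainsi qu'une approximation forte du processus empirique multivari\'e, optimale \`a un facteur logarithmique pr\`es.
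\end{abstract}

\section{Introduction}
Stein \cite{stein} showed that the distance of a random variable $W$ from the normal law can be estimated from an exchangeable pair $(W,W')$ with
\[
\E[W'-W\,|\,W]=-\lambda W .
\]
A remainder was allowed in \cite{rinott}, and random vectors were treated in \cite{cm,rr}. Separately, Barbour \cite{barbour} developed Stein's method for approximation by Brownian motion.

Kasprzak \cite[Theorem 4.1]{kasprzak} brought these two theories together. For an exchangeable pair of processes $(\bY_n,\bY_n')$ with a linear regression property, he bounded $|\E g(\bY_n)-\E g(\mathbf D_n)|$, where $\mathbf D_n$ is a Gaussian mixture and $g$ has a Lipschitz second Fr\'echet derivative. D\"obler and Kasprzak \cite{dk} extended the theorem to vector-valued processes and matrix coefficients.

In this paper we show that the regression property gives a coupling of the paths themselves, and that this coupling is accurate enough to yield optimal rates.

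\subsection{Motivation}
The maximum of a path and the indicator of a boundary crossing are not smooth functionals. The smoothing inequality of Barbour, Ross and Zheng \cite{brz} reaches them, but at a high cost. For processes of Brownian regularity, it turns a bound of order $n^{-1/2}$ for smooth functionals into a L\'evy--Prokhorov bound no better than $n^{-1/20}$.

Far more is known for independent real summands $\xi_i$. In the i.i.d.\ case with exponential moments, Koml\'os, Major and Tusn\'ady \cite{kmt} obtain a uniform error of order $n^{-1/2}\log n$. Sakhanenko \cite{sakh} couples the centred partial sums $S_k$ with Gaussian partial sums $G_k$ so that
\begin{equation}\label{sakh}
\E\max_{k\le n}|S_k-G_k|^p\le C_p\sum_{i=1}^n\E|\xi_i|^p,\qquad p>2 .
\end{equation}
We look for results of this strength that need only an exchangeable pair. Our first example is the main one of \cite{kasprzak}: the partial sums of a random array along a random permutation. Our second is the multivariate empirical process, for which dyadic constructions lose a power of $n$ in high dimensions.

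\subsection{Contribution of the paper}
We prove three results.
\begin{enumerate}[label=(\alph*)]
\item \emph{An abstract approximation theorem} (Theorems \ref{main} and \ref{mainproc}). In its simplest form, it concerns an exchangeable pair of vectors with $\E[X'-X\,|\,X]=-\lambda X$. It provides one Gaussian vector $Z$, with the covariance of $X$, such that
\[
\|\ip{u}{X-Z}\|_p\le Cp\big(\sqrt r+K_p\sqrt p\big)\Big(\frac1\lambda\E|X'-X|^r\Big)^{1/r}
\]
for all unit vectors $u$, all $p\ge2$ and all $r\ge 3p/2$. Here $C$ is universal. The quantity $K_p$ measures the fluctuations of the conditional law of $X'-X$, and it is bounded by a universal constant in our examples. For processes, the theorem bounds the Wasserstein distances for the supremum norm.

\item \emph{A sharp functional combinatorial central limit theorem} (Theorem \ref{combi}). Let $(X_{ij})$ be an array of independent vectors in $\R^d$ and let $\pi$ be a uniform permutation. Then (\ref{sakh}) holds for $\xi_i=X_{i\pi(i)}$, with constant $C_pd^{p/2}$ and with no condition on the covariances. With bounded third moments and normalisation $\sqrt n$, the L\'evy--Prokhorov rate is $n^{-1/8}$, which is best possible. For bounded arrays the Wasserstein rate is $n^{-1/2}(\log n)^{5/2}$.

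\item \emph{A strong approximation of the empirical process} of any distribution function on $\R^d$, with error $n^{-1/2}(\log n)^{d+3/2}$ (Theorem \ref{emp}). For $d\ge3$, the best earlier rate known to us is $n^{-1/6}$, up to logarithms \cite{dmr}.
\end{enumerate}
We do not claim that the powers of $\log n$ are optimal. Our targets are Gaussian processes rather than mixtures. For smooth $g$, the bounds of \cite{kasprzak,dk} can be smaller than those implied by a coupling.

\subsection{Stein's method of exchangeable pairs}
Put $\Delta=X'-X$ and let $\psi$ be odd. By exchangeability, the function
\[
\tau\mapsto\E[\psi(\Delta)g(X+\tau\Delta)]
\]
is odd about $\tau=1/2$. The classical argument uses the fact that its values at $0$ and $1$ add up to zero. Bonis \cite{bonis} and Fang and Koike \cite{fk} obtain Euclidean Wasserstein bounds by adding Gaussian noise, truncating $\Delta$ and expanding in Hermite polynomials. We follow them in these three steps.

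Such expansions contain the deterministic tensors $\lambda^{-1}\E[\ip w\Delta\Delta^{\otimes j}]$, $j=3,5,\dots$. When the covariance is badly conditioned, as it is for a process, these terms obstruct a bound in each direction. We cancel them up to an arbitrary order by combining the even derivatives at $\tau=1/2$ with Euler--Maclaurin weights. This is the main new step. A correction of the same kind is used by Fang, Su, Wang and Wang \cite{fsww} to remove the term of degree two.

\subsection{Stein's method and transport distances}
Our coupling is a version of the F\"ollmer, or stochastic localisation, construction \cite{lehec,eldan}. Eldan, Mikulincer and Zhai \cite{emz} used related embeddings to bound the Euclidean $2$-Wasserstein error by $C\sqrt{d\log n/n}$, for normalised sums of i.i.d.\ vectors in the unit ball of $\R^d$. The logarithm was removed in \cite{fsww} by exploiting the martingale property of the drift, which we exploit too. Those results control the sum of the squared errors over a basis. For the supremum norm we need to control each direction separately.

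\subsection{Functional Stein's method and strong approximation}
Smooth-functional bounds for the combinatorial process are due to Barbour and Janson \cite{bj} for deterministic arrays and to Kasprzak \cite{kasprzak} for random ones. Lipschitz functionals are treated in \cite{cd} for Donsker's theorem and in \cite{ckd} for mixing sequences. Chatterjee \cite{chatterjee} and Bhattacharjee and Goldstein \cite{bg} reach the rate of \cite{kmt} by Stein's method for certain finitely supported step distributions.

The multivariate forms of (\ref{sakh}) known to us concern independent summands, and either restrict $p$ or impose conditions on the covariances; see \cite{einmahl,gz}. For i.i.d.\ vectors and $p=4$, \cite{fsww} gives a bound with a better dependence on $d$ than ours and an additional factor $\log n$. The recent preprint \cite{cmu} on Yurinskii couplings addresses related questions; we have not compared its bounds with ours.

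\subsection{Structure of the paper}
Section \ref{s2} fixes the distances and quotes three moment inequalities. Section \ref{s3} constructs the coupling and proves the Stein identity. The abstract theorem is in Section \ref{s4}, and the two applications are in Sections \ref{s5} and \ref{s6}. A moment inequality for permutations is proved in the appendix.

\section{Distances $\W_p$ and $\dlp$}\label{s2}
Throughout, $H$ is a finite-dimensional Euclidean space with norm $|\cdot|$, and $\|\xi\|_p=(\E|\xi|^p)^{1/p}$. We write $\E^X$ for conditional expectation given $X$, and $[n]=\{1,\dots,n\}$, where $n\ge2$. Constants $C$ are universal, while $C_p$ and $C_d$ depend only on their subscripts. Probability spaces are enlarged when necessary.

Let $\mathbb D_n$ be the space of paths $w:[0,1]\to\R^d$ with $w(0)=0$ and $w(t)=w(\lfloor nt\rfloor/n)$. Put
\[
\|w\|=\sup_t|w(t)|,\qquad \|w\|_{\rm var}=\sum_{k=1}^n\big|w(\tfrac kn)-w(\tfrac{k-1}n)\big| .
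\]
For random paths, let $\W_p(\bY,\bZ)=\inf(\E\|\bY-\bZ\|^p)^{1/p}$, the infimum being over all couplings. This bounds $|\E g(\bY)-\E g(\bZ)|$ for every $g$ that is $1$-Lipschitz for $\|\cdot\|$. By Markov's inequality, the L\'evy--Prokhorov distance for $\|\cdot\|$ satisfies
\begin{equation}\label{lp}
\dlp(\bY,\bZ)\le\W_p(\bY,\bZ)^{p/(p+1)} .
\end{equation}

Let $p\ge2$. Real martingale differences $d_k$ for a filtration $(\G_k)$ satisfy
\begin{align}
\Big\|\sum_kd_k\Big\|_p^2&\le(p-1)\sum_k\|d_k\|_p^2,\label{mz}\\
\Big\|\sum_kd_k\Big\|_p&\le C\sqrt p\,\Big\|\Big(\sum_k\E[d_k^2|\G_{k-1}]\Big)^{1/2}\Big\|_p+Cp\Big(\sum_k\E|d_k|^p\Big)^{1/p};\label{br}
\end{align}
see \cite[Theorem 2.1]{rio09} and \cite[Theorem 4.1]{pinelis}. If $N$ is standard normal and $\mathrm{He}_j$ is the monic Hermite polynomial of degree $j$, hypercontractivity \cite[Chapter 5]{janson} gives
\begin{equation}\label{hyper}
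\|\mathrm{He}_j(N)\|_p\le p^{j/2}\sqrt{j!} .
\end{equation}

We pass between Euclidean and supremum norms by a dyadic factorisation that is standard in discrepancy theory; see for instance \cite{mnt}.

\begin{lemma}\label{fact}
Let $N\ge1$ and $\kappa_N=1+\lceil\log_2N\rceil$. There are vectors $\ba_k,\bb_l$, $k,l\in[N]$, in a Euclidean space such that $\ip{\ba_k}{\bb_l}=\one\{l\le k\}$ and $|\ba_k|^2,|\bb_l|^2\le\kappa_N$.
\end{lemma}
\begin{proof}
Index the coordinates by the dyadic subintervals of $[2^{\kappa_N-1}]$. Let $\bb_l$ indicate those containing $l$. The binary expansion of $k$ partitions $[k]$ into at most $\kappa_N$ dyadic intervals; let $\ba_k$ indicate these.
\end{proof}

\section{Setting up Stein's method for the coupling}\label{s3}
Let $(X,X')$ be a square-integrable exchangeable pair in $H$ and put $\Delta=X'-X$. Let $B$ be a standard Brownian motion in $H$, independent of the pair. Define
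\[
\theta_s=sX+B_s,\qquad\F_s=\sigma(\theta_t:t\le s),\qquad m_s=\E[X|\F_s].
\]
The bridge $(\theta_t-\frac ts\theta_s)_{t\le s}=(B_t-\frac tsB_s)_{t\le s}$ is independent of $(X,X',B_s)$. So, for functions of $(X,X',B_s)$, conditioning on $\F_s$ is the same as conditioning on $\theta_s$.

\subsection{Target measure}
The process $W_s=\theta_s-\int_0^sm_t\,dt$ is a continuous $(\F_s)$-martingale with quadratic covariation $sI$, hence a Brownian motion. Given a symmetric positive semidefinite $\Sigma$, put $U_s=(I+s\Sigma)^{-1}$ and
\begin{equation}\label{Z}
Z=\int_0^\infty\Sigma U_t\,dW_t .
\end{equation}
Since $\frac d{dt}U_t=-\Sigma U_t^2$, we have $\int_s^\infty(\Sigma U_t)^2dt=\Sigma U_s$. In particular, $Z\sim\mathcal N(0,\Sigma)$.

For an $H$-valued $(\F_s)$-martingale $\rho$, put
\[
M_s[\rho]=U_s\rho_s+\int_0^s\Sigma U_t^2\rho_t\,dt .
\]
This is again a martingale, because $\int_{s'}^s\Sigma U_t^2dt=U_{s'}-U_s$.

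\begin{proposition}\label{coupling}
The process $\rho_s=\E[X-\Sigma B_s|\F_s]$ is a martingale. For all $s>0$, $p\ge2$ and $u\in H$,
\[
\|\ip u{X-Z-M_s[\rho]}\|_p\le3\sqrt{p/s}\,|u| .
\]
\end{proposition}
\begin{proof}
The first claim holds because $X-\Sigma B_s$ is a martingale in the larger filtration generated by $X$ and $B$. From $B_s=\theta_s-sX$ we get $U_s\rho_s=m_s-\Sigma U_s\theta_s$. Integration by parts gives
\[
\int_0^s\Sigma U_t\,dW_t=\Sigma U_s\theta_s-\int_0^s\Sigma U_t(m_t-\Sigma U_t\theta_t)\,dt=m_s-M_s[\rho].
\]
Hence
\[
X-Z-M_s[\rho]=(X-m_s)-\int_s^\infty\Sigma U_t\,dW_t .
\]
The first term equals $-(B_s-\E[B_s|\F_s])/s$. The second is Gaussian with covariance $\Sigma U_s\preceq I/s$. Now use (\ref{hyper}) with $j=1$.
\end{proof}

\subsection{Stein identity}
In the next proposition, $\ell(x)$ is a continuous function of $x$ and $B_s$, and the second argument is suppressed.

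\begin{proposition}\label{identity}
Let $s>0$, $r\ge p\ge2$ and $\delta=(8prs)^{-1/2}$. There is a function $\ell$ such that:
\begin{enumerate}[label=\Alph*)]
\item $\E[\psi(\Delta)\ell(\Delta)|\F_s]=0$ for every bounded, measurable, odd $\psi$ vanishing outside $\{|x|\le\delta\}$;
\item $\|\ell(x)-1\|_p\le C\sqrt{ps}\,|x|$ for $|x|\le\delta$;
\item $\|\ell(x)-\ell(-x)-\ip x{B_s}\|_p\le C(|x|/\delta)^{r-1}$ for $|x|\le\delta$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write
\[
L_\tau(x)=\exp\Big(\tau\ip x{B_s}-\frac{\tau^2s|x|^2}2\Big)=\sum_{j\ge0}\frac{\tau^j}{j!}h_j(x).
\]
Then $h_0=1$, $h_1(x)=\ip x{B_s}$ and $h_j(-x)=(-1)^jh_j(x)$. By (\ref{hyper}),
\begin{equation}\label{hj}
\|h_j(x)\|_p\le\sqrt{j!}\,(ps|x|^2)^{j/2}.
\end{equation}
Define $c_k$ by $\frac{z/2}{\sinh(z/2)}=\sum_{k\ge0}c_kz^{2k}$. For $|z|\le2$ this function is bounded by $(2-\sinh1)^{-1}<5/4$, so Cauchy's estimates give $\sum_k|c_k|\le2$. Set
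\[
\ell(x)=\sum_{2k\le r}c_k\,\partial_\tau^{2k}L_\tau(x)\Big|_{\tau=1/2}.
\]

For bounded measurable $g$, a shift of the Gaussian vector $B_s$ by $s\tau\Delta$ shows that
\[
\Gamma(\tau):=\E[\psi(\Delta)L_\tau(\Delta)g(\theta_s)]=\E\big[\psi(\Delta)\,g\big(s(X+\tau\Delta)+B_s\big)\big].
\]
Exchanging $X$ and $X'$ gives $\Gamma(\tau)=-\Gamma(1-\tau)$. By (\ref{hj}), the power series for $\psi(\Delta)L_\tau(\Delta)$ converges absolutely in $L^1$ for every $\tau$. We may therefore differentiate under the expectation. All even derivatives of $\Gamma$ vanish at $1/2$, which proves A).

Next, $\ell=\sum_jf_jh_j$, where
\[
f_j=\sum_{2k\le j\wedge r}\frac{c_k\,2^{-(j-2k)}}{(j-2k)!},\qquad\text{that is,}\qquad\sum_{j\ge0}f_jz^j=e^{z/2}\sum_{2k\le r}c_kz^{2k}.
\]
The odd part of the last function is $z/2-\sinh(z/2)\sum_{2k>r}c_kz^{2k}$ near zero. Thus
\begin{equation}\label{cancel}
f_0=1,\qquad f_1=\tfrac12,\qquad f_j=0\quad\text{for odd $j$ with }3\le j\le r .
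\end{equation}
Since $j!\le2^j(2k)!\,(j-2k)!$, we have $\sqrt{j!}\,|f_j|\le2\,(2(j\wedge r))^{j/2}$ for $j\ge1$. With (\ref{hj}), this gives
\[
\|f_jh_j(x)\|_p\le2\Big(\frac{j\wedge r}r\Big)^{1/2}\Big(\frac{|x|}{2\delta}\Big)^j,\qquad j\ge1 .
\]
For $|x|\le\delta$, the sum over $j\ge1$ is at most $C|x|/(\delta\sqrt r)$, which proves B). By (\ref{cancel}), the random variable in C) is twice the sum of $f_jh_j(x)$ over odd $j>r$. The same estimate therefore proves C).
\end{proof}

\section{An abstract approximation theorem}\label{s4}
Suppose that the exchangeable pair satisfies
\begin{equation}\label{reg}
\E^X[X'-X]=-\Lambda(X-R)
\end{equation}
for an invertible matrix $\Lambda$ and a remainder $R=R(X)$. We assume that $\Lambda$ is a positive multiple of the identity or that $R=0$. Put
\[
\lambda=\|\Lambda^{-1}\|_{\rm op}^{-1},\qquad\Sigma=\tfrac12\Lambda^{-1}\E[\Delta\Delta^T].
\]
In both cases $\Sigma$ is symmetric and positive semidefinite. Indeed, if $R=0$, then $\E X=0$ and $\E[\Delta\Delta^T]=-2\E[\Delta X^T]=2\Lambda\E[XX^T]$, so that $\Sigma=\operatorname{Cov}X$.

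For $\varphi:H\to\R$, define
\[
\nu(\varphi)=\frac1\lambda\E\varphi(\Delta),\qquad\eta(\varphi)=\frac1\lambda\big(\E^X\varphi(\Delta)-\E\varphi(\Delta)\big).
\]
Thus $\nu$ is a symmetric measure of mass $1/\lambda$. Let $K_p$ be the least constant such that
\begin{equation}\label{K}
\|\eta(\varphi)\|_p\le K_p\Big(\sqrt p\,\nu(\varphi^2)^{1/2}+p\,\nu(|\varphi|^p)^{1/p}\Big)\qquad\text{for all }\varphi\in L^p(\nu).
\end{equation}
It is always finite, by Jensen's inequality.

\begin{theorem}\label{main}
Assume (\ref{reg}), with $\Lambda$ and $R$ as above, and let $Z\sim\mathcal N(0,\Sigma)$ be given by (\ref{Z}). For all $p\ge2$, all $r\ge3p/2$ with $\E|X|^r<\infty$, and all $u\in H$,
\[
\|\ip u{X-Z}\|_p\le C|u|\,(\epsilon_1+\epsilon_2+\epsilon_3),
\]
where, with $\beta=(\lambda^{-1}\E|X'-X|^r)^{1/r}$,
\[
\epsilon_1=p\sqrt r\,\beta,\qquad\epsilon_2=p^{3/2}K_p\,\beta,\qquad\epsilon_3=\log(2+\lambda^{-1})\sup_{|v|=1}\|\ip vR\|_p .
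\]
\end{theorem}

Given $\lambda$, the definition of $K_p$ uses no norm on $H$, so it also applies to pairs of paths.

\begin{theorem}\label{mainproc}
Let $(\bY_n,\bY_n')$ be an exchangeable pair in $\mathbb D_n$, and put $\mathbf\Delta=\bY_n'-\bY_n$. Suppose that
\[
\E^{\bY_n}\mathbf\Delta(t)=-\Lambda\big(\bY_n(t)-\mathbf R(t)\big),\qquad t\in[0,1],
\]
where $\Lambda\in\R^{d\times d}$ is invertible, and either $\Lambda$ is a positive multiple of the identity or $\mathbf R=0$. Let $p\ge2$, $r\ge3p/2$ and $\E\|\bY_n\|^r<\infty$. Let $\bZ_n$ be the centred Gaussian process with $\E[\bZ_n(t)\bZ_n(t')^T]=\frac12\Lambda^{-1}\E[\mathbf\Delta(t)\mathbf\Delta(t')^T]$. Then
\begin{multline*}
\W_p(\bY_n,\bZ_n)\le C\sqrt d\,n^{1/p}\log n\,\Big\{p\big(\sqrt r+K_p\sqrt p\big)\Big(\frac1\lambda\E\|\mathbf\Delta\|_{\rm var}^r\Big)^{1/r}\\
+\log(2+\lambda^{-1})\big(\E\|\mathbf R\|_{\rm var}^p\big)^{1/p}\Big\}.
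\end{multline*}
\end{theorem}

\begin{remark}[Relevance of terms in the bound]
The three terms correspond to those of \cite[Theorem 4.1]{kasprzak}. For $r=3$, $\beta^3$ is the analogue of the third-moment term there. The term $\epsilon_2$ replaces the comparison of covariances, and it no longer involves the solution of a Stein equation. The term $\epsilon_3$ accounts for the remainder. The factor $n^{1/p}$ in Theorem \ref{mainproc} is bounded once $p\ge\log n$.
\end{remark}

\begin{remark}
The regression condition of \cite{kasprzak}, applied to the functionals $f(w)=w(t)$, gives the one in Theorem \ref{mainproc}. A general c\`adl\`ag process can be treated by restricting it to a grid. For $p$ at least the logarithm of the number of grid points, the bound depends on that number only through its logarithm.
\end{remark}

The proof has three steps. In \textbf{Step 1} we bound the martingale $\rho$ in each direction, using the Stein identity. In \textbf{Step 2} we add up these bounds over dyadic times. In \textbf{Step 3} we treat the remainder.

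\begin{proof}[Proof of Theorem \ref{main}]
If $\beta=0$, then $Z=0$ and $X=R$, and the claim is clear. Otherwise put $s_0=(8pr\beta^2)^{-1}$. Split the martingale of Proposition \ref{coupling} into two martingales:
\[
\rho_s=\rho_s^0+\rho^1_s,\qquad\rho_s^0=\E[X-R-\Sigma B_s|\F_s],\qquad\rho^1_s=\E[R|\F_s].
\]

\textbf{Step 1.} We claim that, for $0<s\le s_0$ and $w\in H$,
\begin{equation}\label{score}
\|\ip w{\rho_s^0}\|_p\le C(1+K_p)\,p\beta\Big(\sqrt s\,|\Sigma^{1/2}w|+(s/s_0)^{1/4}|w|\Big).
\end{equation}
Let $T=\lambda\Lambda^{-1}$ and $\varphi(x)=\ip w{Tx}$, so that $|\varphi(x)|\le|w||x|$. Below, $\nu$ and $\eta$ act on the variable $x$, with $B_s$ held fixed. Recall that $h_1(x)=\ip x{B_s}$. By (\ref{reg}) and the definition of $\Sigma$,
\begin{equation}\label{three}
\ip w{X-R}=-\eta(\varphi),\qquad\ip w{\Sigma B_s}=\tfrac12\nu(\varphi h_1),\qquad\nu(\varphi^2)\le2|\Sigma^{1/2}w|^2 .
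\end{equation}
To check the last relation, note that $\nu(\varphi^2)=2\ip w{\Sigma T^Tw}$. The matrix $\Sigma T^T=\frac1{2\lambda}T\E[\Delta\Delta^T]T^T$ is symmetric, so it equals $T\Sigma$. Hence $T$ preserves the range of $\Sigma$. On that range, $\Sigma^{-1/2}(T\Sigma)\Sigma^{-1/2}$ is symmetric and similar to $T$, so its eigenvalues are at most $\|T\|_{\rm op}=1$. Thus $T\Sigma\preceq\Sigma$.

Take $\delta$ and $\ell$ from Proposition \ref{identity}, and put $\psi=\varphi\one\{|x|\le\delta\}$ and $\chi=\varphi-\psi$. Conditioning first on $(X,B)$, part A) gives $\E[\eta(\psi\ell)+\nu(\psi\ell)|\F_s]=0$. Combining this with (\ref{three}), we obtain
\begin{equation}\label{four}
\ip w{\rho_s^0}=\E\Big[\nu\big(\psi(\ell-\tfrac12h_1)\big)-\tfrac12\nu(\chi h_1)-\eta(\chi)+\eta\big(\psi(\ell-1)\big)\,\Big|\,\F_s\Big].
\end{equation}
We estimate the four terms in turn. Put $\varepsilon=\beta/\delta=(s/s_0)^{1/2}\le1$. Then
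\begin{equation}\label{tail}
\sqrt{ps}\,\beta\le\varepsilon,\qquad\nu\big(|x|^a\one\{|x|>y\}\big)\le\beta^a(\beta/y)^{r-a}\quad(0\le a\le r,\ y>0).
\end{equation}
Since $\nu$ is symmetric and $\psi$ is odd, only the odd part of $\ell$ contributes to the first term. By part C),
\[
\big\|\nu\big(\psi(\ell-\tfrac12h_1)\big)\big\|_p\le C|w|\,\delta^{1-r}\nu(|x|^r)=C\beta\varepsilon^{r-1}|w| .
\]
By (\ref{hj}), (\ref{K}), (\ref{tail}) and $r\ge3p/2$,
\[
\|\nu(\chi h_1)\|_p\le\sqrt{ps}\,\beta^2|w|\le\beta\varepsilon|w|,\qquad\|\eta(\chi)\|_p\le2K_p\,p\beta\varepsilon^{1/2}|w| .
\]
For the last term, apply (\ref{K}) conditionally on $B_s$, and then integrate over $B_s$. Minkowski's inequality and part B) give
\begin{equation}\label{fluct}
\big\|\eta\big(\psi(\ell-1)\big)\big\|_p\le CK_p\sqrt{ps}\,\Big(\sqrt p\,\nu(\psi^2|x|^2)^{1/2}+p\,\nu(|\psi|^p|x|^p)^{1/p}\Big).
\end{equation}
Let $a\in\{2,p\}$. For $|x|\le\beta$ we have $|\psi|^a|x|^a\le\beta^a(\beta|w|)^{a-2}\varphi^2$. For $|x|>\beta$ we use $|\psi||x|\le|w|\delta^{1/2}|x|^{3/2}$ and (\ref{tail}) with $y=\beta$. Therefore
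\begin{align*}
\nu(|\psi|^a|x|^a)^{1/a}&\le\beta\,\nu(\varphi^2)^{1/a}(\beta|w|)^{1-2/a}+\delta^{1/2}\beta^{3/2}|w|\\
&\le\frac{2\beta}a\,\nu(\varphi^2)^{1/2}+2\beta^2\varepsilon^{-1/2}|w|,
\end{align*}
by the weighted arithmetic--geometric mean inequality. In view of (\ref{three}) and (\ref{tail}), the right side of (\ref{fluct}) is at most
\[
CK_p\,p\beta\big(\sqrt s\,|\Sigma^{1/2}w|+\varepsilon^{1/2}|w|\big).
\]
Inserting the four estimates into (\ref{four}) proves (\ref{score}).

\textbf{Step 2.} Write $M=M[\rho^0]$, $s_k=2^{-k}s_0$ and $\alpha_k=|(s_k\Sigma)^{1/2}U_{s_k}u|$. Let $t\in[s_{k+1},s_k]$. Diagonalising $\Sigma$ shows that both $w=U_tu$ and $w=t\Sigma U_t^2u$ satisfy
\[
|w|\le|u|,\qquad\sqrt t\,|\Sigma^{1/2}w|\le2\alpha_k .
\]
Now
\[
\ip u{M_{s_k}-M_{s_{k+1}}}=\ip{U_{s_k}u}{\rho^0_{s_k}}-\ip{U_{s_{k+1}}u}{\rho^0_{s_{k+1}}}+\int_{s_{k+1}}^{s_k}\ip{t\Sigma U_t^2u}{\rho_t^0}\frac{dt}t .
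\]
By (\ref{score}), its $L^p$ norm is at most $C(1+K_p)p\beta(\alpha_k+2^{-k/4}|u|)$. Moreover $\sum_k\alpha_k^2\le C|u|^2$, because
\[
\sup_{\mu\ge0}\sum_{k\in\mathbb Z}\frac{2^{-k}\mu}{(1+2^{-k}\mu)^2}<\infty .
\]
Also by (\ref{score}), $M_s\to0$ in $L^p$ as $s\to0$. Since $M$ is a martingale, (\ref{mz}) yields
\[
\|\ip u{M_{s_0}}\|_p\le C(1+K_p)p^{3/2}\beta|u|\le C(\epsilon_1+\epsilon_2)|u| .
\]

\textbf{Step 3.} We have $\|\Sigma U_t^2\|_{\rm op}\le\|\Sigma\|_{\rm op}/(1+t\|\Sigma\|_{\rm op})$. Hence
\[
\|\ip u{M_{s_0}[\rho^1]}\|_p\le\big(1+\log(1+s_0\|\Sigma\|_{\rm op})\big)\,|u|\sup_{|v|=1}\|\ip vR\|_p .
\]
H\"older's inequality gives $\|\Sigma\|_{\rm op}\le\nu(|x|^2)\le\beta^2(1+\lambda^{-1})$, so the right side is at most $C\epsilon_3|u|$. Finally, $\sqrt{p/s_0}=\sqrt8\,\epsilon_1$. Proposition \ref{coupling}, with $s=s_0$, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainproc}]
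With the vectors of Lemma \ref{fact} for $N=n$, define
\[
\Psi(w)=\sum_{l=1}^n\bb_l\otimes\big(w(\tfrac ln)-w(\tfrac{l-1}n)\big).
\]
Then $|\Psi(w)|\le\sqrt{\kappa_n}\|w\|_{\rm var}$. If $(e_c)$ is the standard basis of $\R^d$, the $c$th coordinate of $w(k/n)$ is $\ip{\ba_k\otimes e_c}{\Psi(w)}$. In particular, $\Psi$ is injective. So $X=\Psi(\bY_n)$ and $X'=\Psi(\bY_n')$ satisfy (\ref{reg}) with matrix $I\otimes\Lambda$, remainder $\Psi(\mathbf R)$, and the same $\lambda$ and $K_p$.

Let $\bZ_n(k/n)$ have coordinates $\ip{\ba_k\otimes e_c}Z$. This process has the stated covariance. Apply Theorem \ref{main} to each $u=\ba_k\otimes e_c$, for which $|u|\le\sqrt{\kappa_n}$. Passing to the Euclidean norm in $\R^d$ costs a factor $\sqrt d$, and taking the maximum over $k$ costs $n^{1/p}$.
\end{proof}

\section{A Functional Combinatorial Central Limit Theorem}\label{s5}
\subsection{Introduction}
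Let $(X_{ij})_{i,j\in[n]}$ be independent, square-integrable random vectors in $\R^d$. Let $\pi$ be a uniform permutation of $[n]$, independent of the array. For any normalising constant $s_n>0$, put
\[
\bY_n(t)=\frac1{s_n}\sum_{i=1}^{\lfloor nt\rfloor}\big(X_{i\pi(i)}-\E X_{i\pi(i)}\big),\qquad L_p=\frac1{ns_n^p}\sum_{i,j=1}^n\E|X_{ij}|^p .
\]
Let $\bZ_n$ be the centred Gaussian process with the covariance of $\bY_n$. In the setting of \cite[Section 5]{kasprzak}, $\bZ_n$ has the same covariance as the pre-limiting mixture used there, and the same law if the array is deterministic. If the law of $X_{ij}$ does not depend on $j$, the summands of $\bY_n$ are independent.

\subsection{Exchangeable pair setup}
We bound $K_p$ with the following Rosenthal-type inequality, proved in the appendix.

\begin{lemma}\label{ros}
Let $E_1,\dots,E_N$ be disjoint subsets of $[n]$, each with one or two elements. Let $\pi,\omega_1,\dots,\omega_N$ be independent, and let $V_k=v_k(\pi|_{E_k},\omega_k)$ be real random variables in $L^p$, $p\ge2$. Then
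\[
\Big\|\sum_k(V_k-\E V_k)\Big\|_p\le C\sqrt p\,\Big(\sum_k\E V_k^2\Big)^{1/2}+Cp\Big(\sum_k\E|V_k|^p\Big)^{1/p}.
\]
\end{lemma}

\begin{proposition}\label{array}
Let $(A_{ij})$ be an array of independent, square-integrable vectors in $H$, independent of $\pi$, and let $S=\sum_iA_{i\pi(i)}$. There is a vector $Z\sim\mathcal N(0,\operatorname{Cov}S)$ such that, for all $p\ge2$, $r\ge3p/2$ and $u\in H$,
\[
\|\ip u{S-\E S-Z}\|_p\le Cp\sqrt r\,\Big(\frac1n\sum_{i,j}\E|A_{ij}|^r\Big)^{1/r}|u| .
\]
\end{proposition}
\begin{proof}
We add a resampling move to the usual random transposition, which makes the regression exact. Let $(A'_{ij})$ be an independent copy of the array, and put
\[
\Delta_{ij}=A_{i\pi(j)}+A_{j\pi(i)}-A_{i\pi(i)}-A_{j\pi(j)}\quad(i<j),\qquad\Delta_{ii}=A'_{i\pi(i)}-A_{i\pi(i)} .
\]
Choose $(I,J)$ uniformly among the pairs $i\le j$, independently of everything else. Then $X=S-\E S$ and $X'=X+\Delta_{IJ}$ are exchangeable. Given $\pi$ and $(A_{i\pi(i)})_{i\in[n]}$, the conditional mean of $\sum_{i\le j}\Delta_{ij}$ is $\sum_{i,j}\E A_{ij}-nS=-nX$. So (\ref{reg}) holds with $\Lambda$ equal to $\lambda=2/(n+1)$ times the identity, and $R=0$. Consequently,
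\[
\nu(\varphi)=\frac1n\sum_{i\le j}\E\varphi(\Delta_{ij}),\qquad\eta(\varphi)=\E^X\Big[\frac1n\sum_{i\le j}\big(\varphi(\Delta_{ij})-\E\varphi(\Delta_{ij})\big)\Big].
\]

We now use Hoeffding's device of averaging over matchings \cite{hoeffding}. Sort the pairs $i\le j$ into $n$ classes according to $i+j$ modulo $n$. Within a class, the sets $\{i,j\}$ are disjoint. The variable $\varphi(\Delta_{ij})$ depends only on $\pi|_{\{i,j\}}$ and on rows $i,j$ of the two arrays. Apply Lemma \ref{ros} to each class and average over the classes. By the concavity of $y^{1/2}$ and $y^{1/p}$, we get $K_p\le C$.

Finally, let $\mu_i=\frac1n\sum_l\E|A_{il}|^r$. Then $\E|\Delta_{ij}|^r\le\frac124^r(\mu_i+\mu_j)$, so $\beta^r\le4^r\sum_i\mu_i$. Theorem \ref{main} gives the result.
\end{proof}

\subsection{Pre-limiting approximation}
\begin{theorem}\label{combi}
Let $p\ge2$.
\begin{enumerate}[label=(\alph*)]
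\item We have
\[
\W_p(\bY_n,\bZ_n)\le C_p\sqrt d\,L_p^{1/p},\qquad\dlp(\bY_n,\bZ_n)\le C_p\big(d^{p/2}L_p\big)^{1/(p+1)} .
\]
\item If $|X_{ij}|\le\gamma$ almost surely for all $i,j$, then
\[
\W_p(\bY_n,\bZ_n)\le\frac{C\sqrt d\,\gamma}{s_n}\,(p+\log n)^{3/2}\log n .
\]
\end{enumerate}
\end{theorem}

\begin{remark}[Sharpness]
Both bounds in (a) have the optimal order for each $p>2$, even for i.i.d.\ real entries with $\E|X_{ij}|^p\le2$. Put $s_n=\sqrt n$, $\varepsilon=n^{-(p-2)/(2p+2)}$ and $a=\varepsilon\sqrt n=n^{3/(2p+2)}$. Let the entries be symmetric, with modulus $a$ with probability $a^{-p}=\varepsilon/n$, and modulus $1$ otherwise. Then $L_p\le2\varepsilon^{p+1}$.

The process $\bY_n$ has a jump of size $\varepsilon$ with probability at least $\varepsilon/2$. The process $\bZ_n$ has a jump of size at least $\varepsilon/2$ with probability at most $2ne^{-a^2/16}=o(\varepsilon)$. Hence $\dlp(\bY_n,\bZ_n)\ge\varepsilon/4$ for large $n$, and (\ref{lp}) gives the matching lower bound for $\W_p$.

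In (b), the best order for i.i.d.\ signs is $n^{-1/2}\log n$; see \cite{kmt}. Our bound exceeds it by a factor $(\log n)^{3/2}$.
\end{remark}

To avoid logarithms in (a), we sort the entries by size and give each size its own time grid. \textbf{Step 1} constructs the grids, and \textbf{Step 2} couples all sizes at once at their grid points. \textbf{Step 3} controls the paths between grid points. \textbf{Step 4} proves (b).

\begin{proof}[Proof of Theorem \ref{combi}]
For (a), we may assume by scaling that $s_n=1$ and $L_p=1$. Write $\xi_i=X_{i\pi(i)}$, so that $\sum_i\E|\xi_i|^p=1$.

\textbf{Step 1.} Choose $m_*$ with $2^{m_*}\ge n$. For $x\in\R^d$, put
\[
x^{(m)}=x\one\{2^{-m}<|x|\le2^{1-m}\}\quad(1\le m\le m_*),\qquad x^{(0)}=x-\sum_{m=1}^{m_*}x^{(m)} .
\]
For $m\ge1$, Markov's inequality gives $\sum_i\PP(\xi_i^{(m)}\ne0)\le2^{mp}$. Run through $[n]$ from left to right, closing a block whenever these probabilities add up to at least one. This cuts $[n]$ into $N_m\le2^{mp}+1$ consecutive blocks $J$, each satisfying
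\begin{equation}\label{block}
\sum_{i\in J}\PP(\xi_i^{(m)}\ne0)\le2 .
\end{equation}
Let $l(m,i)$ be the number of the block containing $i$. Let $\ba^{(m)}_k,\bb^{(m)}_l$ be the vectors of Lemma \ref{fact} for $N=N_m$. Their squared norms are at most $C_pm$.

\textbf{Step 2.} In an orthogonal direct sum, define
\[
A_{ij}=\bigoplus_{m=1}^{m_*}2^{m/2}\,\bb^{(m)}_{l(m,i)}\otimes X_{ij}^{(m)} .
\]
At most one component is non-zero, so
\[
\frac1n\sum_{i,j}\E|A_{ij}|^{6p}\le\sum_{m\ge1}2^{mp}\big(2^{1-m/2}\sqrt{C_pm}\big)^{6p}\le C_p .
\]
Let $S$ and $Z$ be as in Proposition \ref{array}, which we use with exponents $4p$ and $6p$.

The vector $S$ is the image of $(\xi_i^{(m)})_{i\in[n],\,0\le m\le m_*}$ under a linear map $\Phi$. If $\zeta=(\zeta_i^{(m)})$ is centred Gaussian with the covariance of $(\xi_i^{(m)})$, then $\Phi\zeta$ has the law of $Z$. By sampling from the conditional law, we may therefore construct $\zeta$ so that $\Phi\zeta=Z$. Put
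\[
S_k^{(m)}=\sum_{i\le k}\big(\xi_i^{(m)}-\E\xi_i^{(m)}\big),\qquad G_k^{(m)}=\sum_{i\le k}\zeta_i^{(m)} .
\]
Then $\bY_n(k/n)=\sum_mS_k^{(m)}$, and we may take $\bZ_n(k/n)=\sum_mG_k^{(m)}$.

Let $m\ge1$ and let $k$ be the last point of block $l$. The $c$th coordinate of $S_k^{(m)}-G_k^{(m)}$ is $\ip u{S-\E S-Z}$, where $u=2^{-m/2}\ba^{(m)}_l\otimes e_c$ lies in the $m$th summand. Hence
\begin{equation}\label{ends}
\|S_k^{(m)}-G_k^{(m)}\|_{4p}\le C_p\sqrt{dm}\,2^{-m/2}.
\end{equation}

\textbf{Step 3.} Fix $m\ge0$. Lemma \ref{ros}, with exponent $2$, gives
\[
\operatorname{Var}\sum_i\ip{v_i}{\xi_i^{(m)}}\le C\sum_i\E\ip{v_i}{\xi_i^{(m)}}^2\qquad\text{for all }v_1,\dots,v_n\in\R^d .
\]
So, by adding an independent centred Gaussian vector to $(\zeta_i^{(m)})_i$, we can obtain independent Gaussian vectors with covariances $C\E[\xi_i^{(m)}(\xi_i^{(m)})^T]$. Jensen's and Doob's inequalities then show that, for every interval $J\subset[n]$,
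\begin{equation}\label{gosc}
\Big\|\max_{k\in J}\Big|\sum_{i\in J,\,i\le k}\zeta_i^{(m)}\Big|\Big\|_{4p}\le C_p\Big(\sum_{i\in J}\E|\xi_i^{(m)}|^2\Big)^{1/2}.
\end{equation}

Let $m\ge1$ and let $J$ be one of its blocks. By (\ref{block}), the right side of (\ref{gosc}) is at most $C_p2^{-m}$. The corresponding maximum for $\xi_i^{(m)}-\E\xi_i^{(m)}$ is at most
\[
2^{1-m}\big(2+\#\{i\in J:\xi_i^{(m)}\ne0\}\big).
\]
By Lemma \ref{ros} and (\ref{block}), this too has $L^{4p}$ norm at most $C_p2^{-m}$. Combining these bounds with (\ref{ends}) and taking the maximum over the blocks, we get
\[
\Big\|\max_{k\le n}|S_k^{(m)}-G_k^{(m)}|\Big\|_{4p}\le C_pN_m^{1/(4p)}\sqrt{dm}\,2^{-m/2}\le C_p\sqrt{dm}\,2^{-m/4}.
\]
The sum of these bounds over $m\ge1$ is at most $C_p\sqrt d$.

For $m=0$, either $|\xi_i^{(0)}|>1$ or $|\xi_i^{(0)}|\le1/n$. Hence $\sum_i\E|\xi_i^{(0)}|^a\le2$ for $1\le a\le p$. Lemma \ref{ros} gives $\|\sum_i|\xi_i^{(0)}|\|_p\le C_p$, and so $\|\max_k|S_k^{(0)}|\|_p\le C_p$. By (\ref{gosc}) with $J=[n]$, the same bound holds for $G^{(0)}$. This proves the first bound in (a). The second follows from (\ref{lp}).

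\textbf{Step 4.} For (b), use the pair from the proof of Proposition \ref{array} with $A_{ij}=s_n^{-1}X_{ij}\one_{[i/n,1]}\in\mathbb D_n$. It has $\lambda=2/(n+1)$, $\mathbf R=0$, $\|\mathbf\Delta\|_{\rm var}\le4\gamma/s_n$, and $K_q\le C$ for all $q\ge2$. Apply Theorem \ref{mainproc} with exponents $q=p+\log n$ and $r=2q$, and use $\W_p\le\W_q$.
\end{proof}

\section{Multivariate empirical distribution functions}\label{s6}
\subsection{Introduction}
Let $V_1,\dots,V_n$ be i.i.d.\ vectors in $\R^d$ with an arbitrary distribution function $F$. With inequalities and minima taken coordinatewise, put
\[
\bY_n(x)=\frac1{\sqrt n}\sum_{i=1}^n\big(\one\{V_i\le x\}-F(x)\big),\qquad x\in\R^d .
\]
Let $\bZ$ be the $F$-Brownian bridge, that is, the separable centred Gaussian process with covariance $F(x\wedge y)-F(x)F(y)$.

For $d=1$, the optimal coupling error is $n^{-1/2}\log n$ \cite{kmt}. For the uniform law on the square, Tusn\'ady \cite{tusnady} obtained $n^{-1/2}(\log n)^2$. For the uniform law in dimension $d$, the constructions of \cite{massart,rio94} give $n^{-1/(2d)}$. For arbitrary laws, \cite{dmr} gives $n^{-1/6}$, and also covers dependent sequences. The last two rates hold up to logarithmic factors.

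\subsection{Distance from the Brownian bridge}
\begin{theorem}\label{emp}
For every $n\ge2$ there is a coupling such that, for all $p\ge2$,
\[
\Big\|\sup_{x\in\R^d}|\bY_n(x)-\bZ(x)|\Big\|_p\le\frac{C_d(\log n)^d(p+\log n)^{3/2}}{\sqrt n} .
\]
In particular, for $y\ge2$, the supremum exceeds $eC_dn^{-1/2}(\log n)^d(y+\log n)^{3/2}$ with probability at most $e^{-y}$.
\end{theorem}

In \textbf{Step 1} we reduce the problem to uniform marginals. In \textbf{Step 2} we couple the processes on a grid of mesh $1/n$. In \textbf{Step 3} we bound their oscillations on the cells.

\begin{proof}[Proof of Theorem \ref{emp}]
\textbf{Step 1.} Let $F_1,\dots,F_d$ be the marginals of $F$. By Sklar's theorem, we may write $V_i=(F_c^{-1}(\tilde V_{ic}))_{c\le d}$, where the $\tilde V_i$ are i.i.d.\ with uniform marginals on $[0,1]$. Then $V_i\le x$ if and only if $\tilde V_i\le(F_c(x_c))_{c\le d}$. It therefore suffices to treat uniform marginals and $x\in[0,1]^d$. In this case,
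\begin{equation}\label{incr}
\E(\bZ(x)-\bZ(y))^2\le\sum_{c=1}^d|x_c-y_c| ,
\end{equation}
so $\bZ$ has continuous paths. Both processes vanish when a coordinate of $x$ is zero.

\textbf{Step 2.} Take the vectors of Lemma \ref{fact} for $N=n$, and set
\[
A_i=\bigotimes_{c=1}^d\bb_{\lceil nV_{ic}\rceil},\qquad u_k=\bigotimes_{c=1}^d\ba_{k_c}\quad(k\in[n]^d).
\]
Then $\ip{u_k}{A_i}=\one\{V_i\le k/n\}$ and $|A_i|,|u_k|\le\kappa_n^{d/2}$. The sum $\sum_iA_i$ has the law of $S$ in Proposition \ref{array}, for an array of independent copies of $A_1$. So we may couple the sample with the Gaussian vector $Z$ provided there. The vector $(n^{-1/2}\ip{u_k}Z)_k$ has the law of $(\bZ(k/n))_k$, and we extend it to a copy of $\bZ$ by conditional sampling. This coupling does not depend on $p$.

Put $q=p+\log n$, and use Proposition \ref{array} with exponents $q$ and $2q$. This gives
\[
\sqrt n\,\Big\|\max_{k\in[n]^d}|\bY_n(k/n)-\bZ(k/n)|\Big\|_q\le Cn^{d/q}q^{3/2}n^{1/(2q)}\kappa_n^d\le C_d\,q^{3/2}(\log n)^d .
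\]

\textbf{Step 3.} Let $x^-=(\lfloor nx_c\rfloor/n)_{c\le d}$. If $V_i\le x$ but $V_i\not\le x^-$, then $x_c^-<V_{ic}\le x_c^-+1/n$ for some $c$. Hence
\[
\sqrt n\,\sup_x|\bY_n(x)-\bY_n(x^-)|\le d+d\max_{c\le d,\,l\le n}\#\{i:\lceil nV_{ic}\rceil=l\}.
\]
Each count is binomial with mean one, so its $L^q$ norm is at most $Cq$, by (\ref{br}). The right side therefore has $L^q$ norm at most $C_dq$.

By (\ref{incr}), for $0<\varepsilon\le1$, each cell of the grid is covered by at most $(2/\varepsilon^2)^d$ balls of radius $\varepsilon\sqrt{d/n}$ in the $L^2$ metric of $\bZ$. Dudley's entropy bound and Gaussian concentration \cite[Chapters 3 and 11]{lt} show that the supremum of $|\bZ(x)-\bZ(x^-)|$ over one cell has $L^q$ norm at most $C_d\sqrt{q/n}$. Taking the maximum over the cells costs a factor $(n+1)^{d/q}\le C_d$.

Adding the three bounds proves the moment estimate. The tail estimate is Markov's inequality with $p=y$.
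\end{proof}

\section{Appendix -- technical details of the proof of Theorem \ref{combi}}
\begin{proof}[Proof of Lemma \ref{ros}]
For $n<16$, Minkowski's inequality suffices. For $n\ge16$, we split the sum into at most five parts, and may then assume that $N\le n/4$. Let $\G_k$ be generated by $(\pi|_{E_l},\omega_l)_{l\le k}$. The centred sum equals $\sum_kd_k$, where
\[
d_k=\sum_{l\ge k}\big(\E[V_l|\G_k]-\E[V_l|\G_{k-1}]\big).
\]

Fix $k$ and $a\in\{2,p\}$, and work conditionally on $\G_{k-1}$. The set $O$ of values of $\pi$ not yet revealed has at least $n/2$ elements. For $l\ge k$, the restriction $\pi|_{E_l}$ is a uniform injection into $O$. Its density with respect to its unconditional law is at most
\[
\frac{n(n-1)}{(n/2)(n/2-1)}\le5 .
\]
Therefore
\begin{equation}\label{dens}
\E[|V_l|^a|\G_{k-1}]\le5\,\E|V_l|^a .
\end{equation}

Now let $l>k$. Let $\sigma:E_l\to O$ be a uniform injection, independent of $\pi|_{E_k}$, and write $\E'$ for the average over $\sigma$. Let $\bar v(\sigma)$ be the mean of $v_l(\sigma,\omega_l)$ over $\omega_l$. Let $Q$ be the event that $\sigma(E_l)$ meets $\pi(E_k)$. By symmetry, $Q$ has the same constant probability $\vartheta$ whether we condition on $\sigma$ or on $\pi|_{E_k}$. Also $\vartheta\le4/|O|\le8/n\le1/2$.

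Given $\G_k$, the restriction $\pi|_{E_l}$ has the law of $\sigma$ conditioned on the complement of $Q$. Hence
\[
\E[V_l|\G_k]-\E[V_l|\G_{k-1}]=\frac{\vartheta\,\E'\bar v-\E'[\bar v\one_Q]}{1-\vartheta} .
\]
H\"older's inequality gives $|\E'[\bar v\one_Q]|^a\le\vartheta^{a-1}\E'[|\bar v|^a\one_Q]$. The average of the right side over $\pi|_{E_k}$ is $\vartheta^a\E'|\bar v|^a$. So, by (\ref{dens}), the difference displayed above has conditional $L^a$ norm at most $Cn^{-1}\|V_l\|_a$. Using (\ref{dens}) also for $l=k$, we obtain
\[
\E[|d_k|^a|\G_{k-1}]^{1/a}\le C\Big(\|V_k\|_a+\frac1n\sum_l\|V_l\|_a\Big).
\]
Since $N\le n$, Minkowski's and H\"older's inequalities for finite sums give
\[
\Big(\sum_k\E[|d_k|^a|\G_{k-1}]\Big)^{1/a}\le C\Big(\sum_l\E|V_l|^a\Big)^{1/a}\qquad\text{almost surely.}
\]
Inserting the cases $a=2$ and $a=p$ into (\ref{br}) proves the lemma.
\end{proof}

\end{document}
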